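\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The mixed Littlewood conjecture]{The mixed Littlewood conjecture for almost every pseudo-absolute value and for pairs with bounded ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\D=(n_k)$ be an increasing sequence of integers with $n_0=1$ and $n_k\mid n_{k+1}$, and let $|\cdot|_\D$ be the associated pseudo-absolute value. The mixed Littlewood conjecture of de Mathan and Teuli\'e for $\D$ asserts that $\inf_q q\,|q|_\D\,\|q\alpha\|=0$ for every real $\alpha$. We prove it, with no exceptional $\alpha$, whenever the ratios $n_{k+1}/n_k$ contain every finite word in two multiplicatively independent integers. Consequently it holds for explicit sequences with ratios $2$ and $3$ and, if $d\ge3$, for almost every sequence with ratios at most $d$. We also prove that $\inf_q q\,|q|_\D\,|q|_{\D'}\,\|q\alpha\|=0$ for every real $\alpha$ and any two sequences $\D$, $\D'$ with bounded ratios. This settles the bounded ratio case of a conjecture of Harrap and Haynes.
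\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\D=(n_k)_{k\ge0}$ be a sequence of integers such that $n_0=1$ and every \textit{ratio} $n_k/n_{k-1}$, $k\geq 1$, is an integer $\ge2$. We call $\D$ a \textit{chain}, and a \textit{$d$-chain} if all its ratios are at most $d$. The \textit{pseudo-absolute value} attached to $\D$ is defined on the positive integers by
$$
|q|_\D=\min\{1/n_k : n_k\mid q\}.
$$
For $\D=(p^k)$, $p$ a prime, this is the $p$-adic absolute value. Denote by $\|x\|$ the distance from $x\in\R$ to $\Z$. The \textit{mixed Littlewood conjecture} for $\D$, formulated by B.~de Mathan and O.~Teuli\'e \cite{dMT}, says that
\begin{equation}\label{MLC}
\inf_{q\ge1}\ q\,|q|_\D\,\|q\alpha\|=0
\end{equation}
for every $\alpha\in\R$. The case $\D=(p^k)$ is the $p$-adic Littlewood conjecture. Given a second chain $\D'=(m_l)_{l\ge0}$, S.~Harrap and A.~Haynes \cite[\S1]{HH} conjectured that
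\begin{equation}\label{MLC2}
\inf_{q\ge1}\ q\,|q|_\D\,|q|_{\D'}\,\|q\alpha\|=0
\end{equation}
for every $\alpha\in\R$. They single out the chains with bounded ratios, which play here the role of the badly approximable numbers in Littlewood's original problem.

The following results are known when $\D$ is a geometric progression.

\begin{thm}[\cite{EK}, {\cite[Theorem 1]{HH}}]\label{known}
Let $\D=(a^k)$, where $a\ge2$ is an integer.
\begin{enumerate}
\item[(a)] The set of $\alpha$ for which \eqref{MLC} fails has Hausdorff dimension zero.
\item[(b)] If $\D'=(b^l)$, with $a$ and $b$ multiplicatively independent, then \eqref{MLC2} holds for all $\alpha$.
\item[(c)] Suppose that the terms of $\D'$ involve only finitely many primes, none of which divides $a$, and that $\log m_l\le l^\delta$ for some $\delta$ and all $l\ge2$. Then \eqref{MLC2} holds for all $\alpha$.
\end{enumerate}
\end{thm}

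Parts (a) and (b) are due to M.~Einsiedler and D.~Kleinbock. The first is the counterpart of the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} on Littlewood's conjecture. The second is deduced from H.~Furstenberg's theorem \cite{F} that $\{a^kb^l\alpha\}$ is dense modulo one for irrational $\alpha$, which was made effective in \cite{BLMV}. Part (c), due to Harrap and Haynes, is proved by constructing a measure of positive entropy invariant under $x\mapsto ax$. So these proofs depend on one of the chains being a semigroup. In another direction, \eqref{MLC} is known for special numbers. These include the quadratic irrationals and, more generally, the numbers whose continued fraction has a recurrent tail (see \cite{dMT} and \cite[Theorem 2.3]{BBEK}). D.~Badziahin \cite{Ba} showed by computation that for $\D=(2^k)$ the infimum in \eqref{MLC} never exceeds $1/9$. The function field analogue of the $p$-adic conjecture is false in odd characteristic \cite{LS}. We refer to \cite{Bu} for a survey and to \cite{BPZ} for recent work on the exceptional sets. To our knowledge, the literature contains no chain for which \eqref{MLC} is proved for all $\alpha$.

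Our main result shows that most chains have this property.

\begin{thm}\label{words}
Let $a,b\ge2$ be multiplicatively independent integers. Suppose that the chain $\D$ satisfies the following condition:

\smallskip
$(\ast)$ for every $N\ge1$ and all $w_1,\dots,w_N\in\{a,b\}$ there is an integer $n$ such that $n,\ nw_1,\ nw_1w_2,\ \dots,\ nw_1\cdots w_N$ are terms of $\D$.
\smallskip

\noindent Then \eqref{MLC} holds for every $\alpha\in\R$.
\end{thm}

The condition $(\ast)$ is fulfilled if every finite word in $a$ and $b$ occurs in the sequence of ratios. For instance, the mixed Littlewood conjecture is true for the chain whose ratios
$$
2,\ \ 3,\ \ 2,2,\ \ 2,3,\ \ 3,2,\ \ 3,3,\ \ 2,2,2,\ \ \dots
$$
list all words in $2$ and $3$. Theorem \ref{words} also implies:

\begin{cor}\label{random}
Choose the ratios of $\D$ independently, according to a probability distribution on $\{2,3,\dots\}$ which is not supported on the powers of a single integer. Then, almost surely, \eqref{MLC} holds for every $\alpha\in\R$. In particular, for each $d\ge3$ the mixed Littlewood conjecture is true for almost every $d$-chain.
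\end{cor}

For two chains no genericity is needed.

\begin{thm}\label{pairs}
Let $\D$ and $\D'$ be any two chains with bounded ratios. Then \eqref{MLC2} holds for every $\alpha\in\R$.
\end{thm}

The next theorem connects the two problems. We say that $\D$ and $\D'$ are \textit{independent} if the products $n_km_l$, $k,l\ge0$, are pairwise distinct. This is so when every $n_k$ is coprime to every $m_l$, and also for $(a^k)$ and $(b^l)$ with $a$, $b$ as in Theorem \ref{words}. Given a sequence $\xi=(\xi_1,\xi_2,\dots)$ of zeros and ones, put
\begin{equation}\label{shuffle}
k_j=\xi_1+\dots+\xi_j\quad\text{and}\quad c_j=n_{k_j}m_{j-k_j},\qquad j\ge0.
\end{equation}
The ratios of the chain $\D_\xi=(c_j)$ are obtained by interleaving those of $\D$ and $\D'$. We call $\D_\xi$ a \textit{shuffle} of $\D$ and $\D'$. For $0<\theta<1$ let $\PP_\theta$ be the law under which the $\xi_j$ are independent and equal to $1$ with probability $\theta$.

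\begin{thm}\label{shuffles}
Let $\D$ and $\D'$ be independent chains with bounded ratios and let $0<\theta<1$. Then for $\PP_\theta$-almost every $\xi$ the chain $\D_\xi$ satisfies \eqref{MLC} for every $\alpha\in\R$.
\end{thm}

Thus any chain with bounded ratios satisfies the conjecture after a new prime has been inserted among its ratios at random, with as small a frequency as we please. Theorems \ref{words} and \ref{shuffles} are both deduced from a statement about finite chains, Theorem \ref{finite}, in which the probability of failure is exponentially small.

We do not settle the $p$-adic Littlewood conjecture, and we do not treat \eqref{MLC2} for general chains with unbounded ratios. The examples in \S7 show that the hypothesis of Corollary \ref{random} cannot be dropped, and that its null set cannot be replaced by a set of smaller Hausdorff dimension, without proving \eqref{MLC} for a geometric progression.

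Our starting point is the dichotomy found by G.~Tomanov \cite{T} for locally divergent orbits of maximal tori on $\mathcal S$-arithmetic quotients. If $\#\mathcal S=2$, the closure of such an orbit is a finite union of orbits. If $\#\mathcal S>2$, the $\mathcal S$-units are not discrete at a single place. Conjugation by them then spreads a unipotent displacement at that place over a large set, and the closure is large (see \cite[Proposition 3.2 and \S6.5]{T}). Over $\Q$ the same principle underlies \cite{F}. The problem \eqref{MLC} concerns a point of such a quotient which is unipotent at the real place and trivial at the finite places. The $p$-adic conjecture involves two places. A chain in two primes involves three, but it traces only a path in the group of units, so the results of \cite{T} and \cite{F} do not apply to it.

We recover the effect of the third place in three steps. In \S3 we show that the spreading survives when the group of units is replaced by the product of two paths. The passage from Baker's theorem to the box dimension of a difference set follows \cite{HH}, which builds on \cite{BLMV}; compare also the multi-rotation orbits of \cite{FX}. In \S4 we show that finitely many terms of a $d$-chain confine every potential exception to a set of very small box dimension, which does not depend on the chain. This adapts the entropy argument of \cite{EKL} and \cite{EK}. It is possible because E.~Lindenstrauss's theorem \cite{L} requires only recurrence at the finite places. These two steps give Theorem \ref{pairs}. In \S6 we show that a random path eliminates each potential exception at a fixed exponential rate, and that there are too few of them for any to survive.

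\section{Preliminaries: notation and quoted results}

\subsection{Numbers}
Put $\TT=\R/\Z$. For $E\subset\TT$ and $0<r<1$ we denote by $\cov(E,r)$ the least number of closed arcs of length $r$ which cover $E$. For $x\in\TT$ (or $x\in\R$) and $0<\varepsilon<1$ let
$$
M(x)=\inf_{q\ge1}q\|qx\|\quad\text{and}\quad B_\varepsilon=\{x\in\TT: M(x)\ge\varepsilon\}.
$$
The set $B_\varepsilon$ is closed and contains no rational point. For every integer $n\ge1$ the definition gives
\begin{equation}\label{lip}
M(x)/n\le M(nx)\le nM(x).
\end{equation}

\begin{lem}\label{reform}
Let $\D=(n_k)$ and $\D'=(m_l)$ be chains and let $\alpha\in\R$.
\begin{enumerate}
\item[(a)] The infimum in \eqref{MLC} equals $\inf_kM(n_k\alpha)$.
\item[(b)] For all $k$ and $l$, the infimum in \eqref{MLC2} is at most $M(n_km_l\alpha)$ and at most $1/\gcd(n_k,m_l)$.
\end{enumerate}
\end{lem}

{\bf Proof.} If $q=n_kq'$ then $q|q|_\D\|q\alpha\|\le q'\|q'n_k\alpha\|$, with equality when $n_k$ is the largest term of $\D$ dividing $q$. This proves (a). For (b) take $q=n_km_lq'$ and $q=\operatorname{lcm}(n_k,m_l)$, respectively. \qed

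\medskip

A \textit{tail} of $\D$ is a chain $(n_{k+i}/n_k)_{i\ge0}$ with $k$ fixed. Tails of independent chains are independent. We identify a $d$-chain with its sequence of ratios, so that the $d$-chains form the compact space $\Sigma=\{2,\dots,d\}^{\N}$, where $\N=\{1,2,\dots\}$. The independent pairs form a closed subset of $\Sigma\times\Sigma$.

We use the following case of Baker's theorem on linear forms in logarithms.

\begin{thm}[\cite{BW}]\label{baker}
For every $d\ge2$ there is $\kappa=\kappa(d)>0$ such that
$$
\Big|\sum_{p\le d}b_p\log p\Big|\ge(3\max_p|b_p|)^{-\kappa}
$$
for all integers $b_p$, indexed by the primes $p\le d$ and not all zero.
\end{thm}

\subsection{Groups}\label{groups}
Fix $d\ge2$ and let $P$ be the product of the primes $p\le d$. Put
$$
L=\prod_{p\le d}\SL_2(\Q_p),\qquad G=\SL_2(\R)\times L,\qquad \Gamma=\SL_2(\Z[1/P]).
$$
The group $\Gamma$ is embedded diagonally as a lattice in $G$, and it meets each of the two factors trivially. Let $X=G/\Gamma$, with the metric induced by a right invariant metric on $G$, and let $\pi:G\to X$ be the quotient map. The normal subgroup $\SL_2(\R)$ acts freely on $X$.

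With $K=\prod_{p\le d}\SL_2(\Z_p)$ we have $G=(\SL_2(\R)\times K)\Gamma$. The formula $\varphi(\pi(g,k))=g\Z^2$, $k\in K$, defines a continuous, proper, $\SL_2(\R)$-equivariant map $\varphi$ from $X$ onto the space of unimodular lattices in $\R^2$. This space is a single non-compact $\SL_2(\R)$-orbit. Hence no $\SL_2(\R)$-invariant probability measure on $X$ has compact support.

In $\SL_2(\R)$ we use the elements
$$
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},
$$
and the group $A=\{a_t:t\in\R\}$. For $t,x\in\R$ put $z(t,x)=\pi(a_tu(x),1)$.

Let $s$ be a positive integer with no prime factor greater than $d$. Then $\diag(s,s^{-1})\in\Gamma$, and we denote by $\tau(s)$ its component in $L$. The map $\tau$ is multiplicative, and $\tau(s)$ leaves every compact subset of $L$ as $s\to\infty$. Multiplying on the right by $\diag(s^{-1},s)\in\Gamma$, we get
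\begin{equation}\label{unit}
\tau(s)\,z(t,x)=z(t-\log s,\ s^2x).
\end{equation}

\subsection{Measures}
A Borel probability measure $\nu$ on $X$ is \textit{$L$-recurrent} if, for every Borel set $E\subset X$ and $\nu$-almost every $z\in E$, the set $\{g\in L: gz\in E\}$ is unbounded. This property passes to the normalized restriction of $\nu$ to any set of positive measure.

\begin{thm}[{\cite[Theorem 1.1]{L}}]\label{lind}
Let $\nu$ be an $A$-invariant and $L$-recurrent probability measure on $X$. If $a_1$ has positive entropy with respect to almost every $A$-ergodic component of $\nu$, then $\nu$ is $\SL_2(\R)$-invariant.
\end{thm}

We use freely the variational principle and the behaviour of entropy under convex combinations and ergodic decomposition \cite{W}. A continuous self-map $T$ of a compact metric space is \textit{entropy expansive} if there is $r>0$ such that, for every point $y$, the set
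$$
\{y':\dist(T^jy',T^jy)\le r\ \text{for all}\ j\ge0\}
$$
has zero topological entropy. For such a map the function $\mu\mapsto h_\mu(T)$ is finite and upper semicontinuous on the space of invariant probability measures (see \cite{Bo} and \cite{Mi}).

\section{On the products of two chains}

The products $n_km_l$ do not form a semigroup, so the set below need not be invariant under any multiplication. A repeated block of ratios takes the place of invariance.

\begin{prop}\label{large}
Let $\D=(n_k)$ and $\D'=(m_l)$ be independent $d$-chains, let $x\in\TT$ be irrational, and put $E=\{n_km_lx: k,l\ge0\}$. There is $c=c(d)\in(0,1)$ such that, with $\kappa$ as in Theorem \ref{baker},
$$
\cov(E,cR^{-\kappa})\ge R^{1/2}\quad\text{for every integer }R\ge1.
$$
\end{prop}

{\bf Proof.} There are finitely many blocks of $R$ ratios. Hence there are integers $v_0=1,v_1,\dots,v_R$ such that $n_{k+i}=v_in_k$, $0\le i\le R$, for infinitely many $k$. Since $\TT$ is compact and $x$ is irrational, two of these indices $k<k'$ satisfy
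$$
0<\delta:=\|(n_{k'}-n_k)x\|<\tfrac12d^{-R}.
$$
For $0\le i\le R$ and $l\ge0$ we have $n_{k'+i}m_lx-n_{k+i}m_lx=\pm v_im_l\delta$ in $\TT$. The set $E-E$ is symmetric, so it contains all the points $v_im_l\delta$.

Since $v_i\delta<1/2$, there is a largest index $l_i$ with $y_i:=v_im_{l_i}\delta\le1/2$. Then
$$
\frac1{2d}<y_i\le\frac12\quad\text{and}\quad l_0\ge l_1\ge\dots\ge l_R.
$$
The numbers $y_i=n_{k+i}m_{l_i}\delta/n_k$ are pairwise distinct, because the chains are independent. For $i<j$ write
$$
\frac{y_j}{y_i}=\frac{v_j/v_i}{m_{l_i}/m_{l_j}}.
$$
The numerator is an integer not exceeding $d^R$. The denominator is an integer not exceeding $d^{R+1}$, since $y_i/y_j<d$. Neither has a prime factor greater than $d$. Therefore
$$
\log(y_j/y_i)=\sum_{p\le d}b_p\log p\ne0,\quad\text{with}\quad |b_p|\le2R\log_2d.
$$
By Theorem \ref{baker} and the mean value theorem,
$$
|y_i-y_j|\ge\frac1{2d}\,|\log(y_j/y_i)|\ge3cR^{-\kappa},\quad\text{where}\quad c=\frac{(6\log_2d)^{-\kappa}}{6d}.
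$$
As $y_i,y_j\in[0,1/2]$, the number $|y_i-y_j|$ is also their distance in $\TT$.

If $E$ is covered by $J$ arcs of length $cR^{-\kappa}$, then $E-E$ is covered by $J^2$ arcs of length $2cR^{-\kappa}$. Each of the latter contains at most one $y_i$. So $J^2\ge R+1$. \qed

\section{Bounded orbits along a chain}

\subsection{The covering estimate}
Given $0<\varepsilon<1$, $d\ge2$ and $N\ge0$, let $Y_N(\varepsilon,d)$ be the set of all $x\in\TT$ for which there exists a $d$-chain $(n_k)$ with
$$
n_kx\in B_\varepsilon\quad\text{for all }0\le k\le N.
$$
Note that the chain may depend on $x$.

\begin{prop}\label{small}
For all $0<\varepsilon<1$, $d\ge2$ and $\eta>0$ there exist $N$ and $C$ such that
$$
\cov(Y_N(\varepsilon,d),r)\le Cr^{-\eta}\quad\text{for all }0<r<1.
$$
\end{prop}

Up to the end of this section $\varepsilon$ and $d$ are fixed, and we use the notation of \S\ref{groups}.

\subsection{Passage to $X$}
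Put $\varepsilon'=\varepsilon/P$. Let $\CC$ be the set of all $z\in X$ such that every non-zero vector of the lattice $\varphi(z)$ has sup-norm at least $\sqrt{\varepsilon'}$. By Mahler's criterion $\CC$ is compact. The lattice $\varphi(z(t,x))$ consists of the vectors $(e^t(q'+qx),e^{-t}q)$ with $q,q'\in\Z$. Looking at the product of the coordinates if $q\ne0$, and at the first coordinate if $q=0$, we see that
\begin{equation}\label{dani}
z(t,x)\in\CC\quad\text{whenever}\quad M(x)\ge\varepsilon'\ \text{and}\ t\ge0.
\end{equation}

For $\omega\in\Sigma$ write $s_j(\omega)=\omega_1\cdots\omega_j$ and $s_0(\omega)=1$. Define
$$
\Omega_m=\{(\omega,z)\in\Sigma\times X:\ a_t\tau(s_j(\omega))z\in\CC\ \text{for all}\ t\ge0,\ 0\le j\le m\}
$$
and $\Omega=\bigcap_m\Omega_m$. These are closed subsets of $\Sigma\times\CC$. Let $X_m$ and $X_\infty$ be the projections of $\Omega_m$ and $\Omega$ to $X$. They are compact, and each is mapped into itself by $a_t$, $t\ge0$. The sets $X_m$ decrease and, by compactness, their intersection is $X_\infty$.

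\begin{lem}\label{lift}
Let $2^N\ge Pd^{2m}$ and let $x\in\R$ represent a point of $Y_N(\varepsilon,d)$. Then $z(t,x)\in X_m$ for all $t\ge m\log d$.
\end{lem}

{\bf Proof.} Let $(n_k)$ be a $d$-chain with $M(n_kx)\ge\varepsilon$ for $k\le N$. Write $n_k=f_kg_k^2$ with $f_k$ squarefree. Then $f_k\mid P$, and \eqref{lip} gives $M(g_k^2x)\ge\varepsilon'$ for $k\le N$. Comparing the exponents of each prime, we see that $g_k/g_{k-1}$ is an integer dividing $n_k/n_{k-1}$. So it is at most $d$. Also $g_0=1$ and $g_N^2\ge2^N/P\ge d^{2m}$. Hence at least $m$ of the quotients $g_k/g_{k-1}$, $k\le N$, differ from $1$. Omitting repetitions among the $g_k$, we obtain $\omega\in\Sigma$ with $M(s_j(\omega)^2x)\ge\varepsilon'$ for $0\le j\le m$. Since $\log s_j(\omega)\le m\log d$ for these $j$, it follows from \eqref{unit} and \eqref{dani} that $(\omega,z(t,x))\in\Omega_m$ for $t\ge m\log d$. \qed

\subsection{Vanishing of the entropy}

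\begin{lem}\label{entropy}
If $X_\infty$ is not empty, then $a_1:X_\infty\to X_\infty$ has zero topological entropy.
\end{lem}

{\bf Proof.} Let $a_t$, $t\ge0$, act on $\Omega$ through the second coordinate. With $\sigma$ the shift on $\Sigma$, put
$$
\Phi(\omega,z)=(\sigma\omega,\ \tau(\omega_1)z).
$$
Since $s_j(\sigma\omega)\,\omega_1=s_{j+1}(\omega)$, the continuous map $\Phi$ sends $\Omega$ into itself. It commutes with every $a_t$.

We first check that $a_1$ is entropy expansive on $\Omega$. The injectivity radius of $X$ is bounded from below on $\CC$. So the following holds if $r>0$ is small and $V$ is the closed ball of radius $r$ about the identity of $G$. If $z\in X_\infty$ and $\dist(a_jz',a_jz)\le r$ for all $j\ge0$, then $z'=gz$, where $a_jga_{-j}\in V$ for all $j\ge0$. This forces $g$ to lie in the group $Q$ of elements whose real component is lower triangular. Conjugation by $a_j$, $j\ge0$, is an equicontinuous family on $Q$. Hence the set $\Sigma\times(V\cap Q)z$ has zero entropy, as required.

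Suppose that the lemma is false. Since $X_\infty$ is a factor of $\Omega$, the topological entropy $h$ of $a_1$ on $\Omega$ is positive. Let $\mathcal M$ be the set of $a_1$-invariant probability measures on $\Omega$ of entropy $h$. By the variational principle and upper semicontinuity, $\mathcal M$ is non-empty and compact, and it is convex. The maps $a_t$, $t\ge0$, are injective and commute with $a_1$, so they send $\mathcal M$ into itself. The same is true for $\Phi$. Indeed, $\Phi$ is injective on each of the finitely many $a_1$-invariant sets $\{\omega_1=s\}$, and entropy is affine. By the Markov--Kakutani fixed point theorem, some $\mu\in\mathcal M$ is invariant under $\Phi$ and under all $a_t$, $t\ge0$.

Let $\nu$ be the projection of $\mu$ to $X$. It is $A$-invariant and supported in $\CC$. Since $a_1$ acts trivially on $\Sigma$, we have $h_\nu(a_1)=h_\mu(a_1)>0$.

Let $E\subset X$ be a Borel set. By Poincar\'e's recurrence theorem for $\Phi$, for $\mu$-almost every $(\omega,z)$ with $z\in E$ there are infinitely many $j$ with $\tau(s_j(\omega))z\in E$. As $s_j(\omega)\ge2^j$, the elements $\tau(s_j(\omega))$ leave every compact subset of $L$. So $\nu$ is $L$-recurrent.

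The points whose $A$-ergodic component has positive entropy form an $A$-invariant set of positive $\nu$-measure. The normalized restriction of $\nu$ to this set satisfies the hypotheses of Theorem \ref{lind}. It is therefore $\SL_2(\R)$-invariant. But it has compact support, which is impossible by \S\ref{groups}. \qed

\subsection{Proof of Proposition \ref{small}}
If $X_\infty$ is empty then some $X_m$ is empty, and $Y_N(\varepsilon,d)$ is empty for large $N$ by Lemma \ref{lift}. Assume that $X_\infty\ne\emptyset$.

Since $\SL_2(\R)$ acts freely and $\CC$ is compact, there is $\rho>0$ such that
\begin{equation}\label{sep}
\dist(u(y)z,z)\ge2\rho\quad\text{for all }z\in\CC\text{ and }1\le|y|\le e^2.
\end{equation}
By Lemma \ref{entropy} there are an integer $n\ge1$ and at most $e^{\eta n}$ points $z_i\in X_\infty$ such that the open sets
$$
U_i=\{z\in X:\dist(a_jz,a_jz_i)<\rho\ \text{for}\ 0\le j<n\}
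$$
cover $X_\infty$. By compactness they cover $X_m$ for some $m$. Fix $N$ with $2^N\ge Pd^{2m}$ and put $t_0=m\log d$.

Let $k\ge1$, and let $x\in[0,1)$ represent a point of $Y_N(\varepsilon,d)$. By Lemma \ref{lift} we can choose an \textit{itinerary} $(i_0,\dots,i_{k-1})$ of $x$, that is, indices such that $z(t_0+jn,x)\in U_{i_j}$ for $0\le j<k$. There are at most $e^{\eta nk}$ itineraries.

Suppose that $x$ and $x'$ have the same itinerary and that $|x-x'|<e^{-2t_0}$. Put $y_j=e^{2(t_0+j)}(x'-x)$, so that
$$
z(t_0+j,x')=u(y_j)\,z(t_0+j,x).
$$
For $0\le j<kn$ the points $z(t_0+j,x')$ and $z(t_0+j,x)$ lie in $\CC$ at distance less than $2\rho$. By \eqref{sep}, $|y_j|\notin[1,e^2]$. Since $|y_0|<1$ and $y_{j+1}=e^2y_j$, it follows that $|y_{kn-1}|<1$. Hence $|x-x'|<e^{2-2kn}$.

Divide $[0,1)$ into $d^{2m}$ half-open intervals of length $e^{-2t_0}$. In each of them, the points with a given itinerary fit in an arc of length $e^{2-2kn}$. So $Y_N(\varepsilon,d)$ is covered by at most $d^{2m}e^{\eta nk}$ such arcs. Given $0<r<1$, take the least $k\geq 1$ with $e^{2-2kn}\le r$. Then $e^{nk}\le e^{n+1}r^{-1/2}$, and the proposition holds with $C=d^{2m}e^{\eta(n+1)}$. \qed

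\section{Proof of Theorem \ref{pairs}}

We begin with independent chains.

\begin{prop}\label{grid}
Let $(n_k)$ and $(m_l)$ be independent $d$-chains. Then $\inf_{k,l}M(n_km_lx)=0$ for every $x\in\TT$.
\end{prop}

{\bf Proof.} Otherwise $E=\{n_km_lx:k,l\ge0\}$ is contained in some $B_\varepsilon$. In particular $x$ is irrational. The multiples of $n_km_lx$ by the terms of the tail $(n_{k+i}/n_k)_i$ lie in $E$. Therefore $E\subset Y_N(\varepsilon,d)$ for every $N$. Propositions \ref{large} and \ref{small}, the latter with $\eta=1/(4\kappa)$, give
$$
R^{1/2}\le\cov(E,cR^{-\kappa})\le Cc^{-\eta}R^{1/4}
$$
for all $R\ge1$, which is absurd. \qed

\medskip

Now let $\D=(n_k)$ and $\D'=(m_l)$ be arbitrary $d$-chains and let $\alpha\in\R$. If some prime divides infinitely many ratios of $\D$ and infinitely many ratios of $\D'$, then $\gcd(n_k,m_k)\to\infty$, and \eqref{MLC2} follows from Lemma \ref{reform}(b).

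Suppose that there is no such prime. Only the primes $p\le d$ occur in the ratios. So there is $k_0$ such that the terms of the tail $(n_{k_0+i}/n_{k_0})_i$ are coprime to those of the tail $(m_{k_0+j}/m_{k_0})_j$. These tails are independent. Applying Proposition \ref{grid} to them and to $x=n_{k_0}m_{k_0}\alpha$, we get $\inf_{k,l}M(n_km_l\alpha)=0$. Again \eqref{MLC2} follows from Lemma \ref{reform}(b). \qed

\section{Proofs of Theorem \ref{words} and Theorem \ref{shuffles}}

\subsection{A uniform version of Proposition \ref{grid}}

\begin{lem}\label{holes}
For all $0<\varepsilon<1$ and $d\ge2$ there is an integer $R\ge2$ with the following property. If $(n_k)$ and $(m_l)$ are independent $d$-chains and $I\subset\TT$ is an arc of length at most $1/R$, then
$$
(n_km_lI)\cap B_\varepsilon=\emptyset\quad\text{for some }0\le k,l\le R.
$$
\end{lem}

{\bf Proof.} Suppose that for every $R$ the property fails for some pair of chains and some arc $I_R$. Along a subsequence, the pairs converge to an independent pair $(n_k)$, $(m_l)$ and the arcs shrink to a point $x$. Fix $k$ and $l$. For all large $R$ in the subsequence, the $R$-th pair has $n_k$ and $m_l$ as its terms of index $k$ and $l$, so $n_km_lI_R$ meets $B_\varepsilon$. Since $B_\varepsilon$ is closed, $n_km_lx\in B_\varepsilon$. This holds for all $k$ and $l$, contrary to Proposition \ref{grid}. \qed

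\subsection{Finite shuffles}

\begin{thm}\label{finite}
For all $0<\varepsilon<1$, $d\ge2$ and $0<\theta<1$ there are $C_1>0$ and $0<\lambda<1$ with the following property. Let $\D$ and $\D'$ be independent $d$-chains and let $(c_j)$ be their shuffle \eqref{shuffle}. Then for every $N\ge0$
$$
\PP_\theta\big(\text{there is }x\in\TT\text{ with }c_jx\in B_\varepsilon\text{ for all }0\le j\le N\big)\le C_1\lambda^N.
$$
\end{thm}

{\bf Proof.} Denote the event in question by $\mathcal E_N$. It depends only on $\xi_1,\dots,\xi_N$, and it decreases with $N$. Take $R$ from Lemma \ref{holes} and put
$$
\ell=2R,\qquad\gamma=\min(\theta,1-\theta)^{\ell}.
$$
Choose $\eta>0$ so small that
$$
\lambda_0:=(1-\gamma)\,d^{\ell\eta}<1.
$$
For this $\eta$, Proposition \ref{small} provides $N_0$ and $C$ such that the set $Y=Y_{N_0}(\varepsilon,d)$ satisfies $\cov(Y,r)\le Cr^{-\eta}$. It is essential that $\gamma$ is fixed before $\eta$, and that $Y$ does not depend on $\xi$.

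Let $n\geq 1$ be such that $\ell n\ge N_0$, and put $r=d^{-\ell n}/R$. Fix an arc $J$ of length $r$. For $0\le i\le n$ let $\mathcal A_i(J)$ be the event that $c_jJ$ meets $B_\varepsilon$ for every $j\le i\ell$. We claim that
\begin{equation}\label{decay}
\PP_\theta(\mathcal A_{i+1}(J))\le(1-\gamma)\,\PP_\theta(\mathcal A_i(J)),\qquad0\le i<n.
\end{equation}
Indeed, condition on $\xi_1,\dots,\xi_{i\ell}$. They determine whether $\mathcal A_i(J)$ occurs. They also determine the indices $k'=k_{i\ell}$ and $l'=i\ell-k'$, for which $c_{i\ell}=n_{k'}m_{l'}$. The arc $I=c_{i\ell}J$ has length at most $d^{i\ell}r\le1/R$. Apply Lemma \ref{holes} to $I$ and to the tails of $\D$ and $\D'$ starting at $k'$ and $l'$. We obtain $0\le k,l\le R$ such that $n_{k'+k}m_{l'+l}J$ misses $B_\varepsilon$. With conditional probability $\theta^k(1-\theta)^l\ge\gamma$, the sequence $\xi$ continues with $k$ ones followed by $l$ zeros. In that case $c_{i\ell+k+l}=n_{k'+k}m_{l'+l}$, and since $k+l\le\ell$ the event $\mathcal A_{i+1}(J)$ does not occur. This proves \eqref{decay}. Hence $\PP_\theta(\mathcal A_n(J))\le(1-\gamma)^n$.

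Fix a cover of $Y$ by at most $Cr^{-\eta}$ arcs of length $r$. Suppose that $\mathcal E_{\ell n}$ occurs, and let $x$ be a point as in its definition. Since $(c_j)$ is a $d$-chain and $\ell n\ge N_0$, we have $x\in Y$. So $\mathcal A_n(J)$ occurs for an arc $J$ of the cover which contains $x$. Therefore
$$
\PP_\theta(\mathcal E_{\ell n})\le Cr^{-\eta}(1-\gamma)^n=CR^{\eta}\lambda_0^{\,n}.
$$
The theorem follows, with $\lambda=\lambda_0^{1/\ell}$ and a suitable $C_1$. \qed

\subsection{Proof of Theorem \ref{shuffles}}
Suppose that \eqref{MLC} fails for $\D_\xi$ and some $\alpha$. By Lemma \ref{reform}(a) there is an integer $i\ge2$ with $c_j\alpha\in B_{1/i}$ for all $j$. For each $i$, Theorem \ref{finite} shows that the set of $\xi$ admitting such an $\alpha$ has probability zero. It remains to take the union over $i$. \qed

\subsection{Proof of Theorem \ref{words}}
Let $0<\varepsilon<1$. The chains $(a^k)$ and $(b^l)$ are independent, and their shuffles have ratios $a$ and $b$. Apply Theorem \ref{finite} to them with $\theta=1/2$, and take $N\geq 1$ with $C_1\lambda^N<1$. We obtain $w_1,\dots,w_N\in\{a,b\}$ such that
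$$
\min_{0\le j\le N}M(w_1\cdots w_j\,x)<\varepsilon\quad\text{for every }x\in\TT.
$$
Let $n$ be given by $(\ast)$ for this word. Taking $x=n\alpha$, we find a term $n_k$ of $\D$ with $M(n_k\alpha)<\varepsilon$. Since $\varepsilon$ is arbitrary, \eqref{MLC} follows from Lemma \ref{reform}(a). \qed

\medskip

{\bf Proof of Corollary \ref{random}.} A set of integers $\ge2$ which are pairwise multiplicatively dependent consists of powers of one integer. So the support of the distribution contains multiplicatively independent $a$ and $b$. Almost surely each of the countably many words in $a$ and $b$ occurs among the ratios, and then Theorem \ref{words} applies. \qed

\section{Examples}

We conclude with examples which indicate the range of Theorem \ref{words} and its relation to the case of geometric progressions.

Call two chains \textit{equivalent} if there is a finite set $F$ of positive rational numbers such that every term of either chain is the product of a term of the other and an element of $F$. By \eqref{lip} and Lemma \ref{reform}(a), equivalent chains satisfy \eqref{MLC} for the same numbers $\alpha$.

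\subsection{Residual sets and sparse insertions}
For $d\ge3$, the $d$-chains whose ratios contain every word in $2$ and $3$ form a dense $G_\delta$ subset of $\Sigma$. So the mixed Littlewood conjecture also holds generically in the sense of Baire. The words may be placed as far apart as we wish, and the gaps may be filled with the ratio $2$. Thus the conjecture holds for some chains whose ratios differ from those of $(2^k)$ only on a set of density zero.

\subsection{Markov chains}
Let $v_1,v_2,\dots$ be an irreducible Markov chain with finitely many states. Attach to each state $v$ an integer $f(v)\ge2$, and let $\D$ have the ratios $f(v_k)$. Fix a state $v$. The \textit{weight} of a loop at $v$ of positive probability is the product of the values of $f$ along it, with $v$ counted once for its two endpoints. There are two cases.

Suppose that two loops have multiplicatively independent weights $a$ and $b$. Almost surely the trajectory contains every finite concatenation of these loops. Then $(\ast)$ holds, and \eqref{MLC} is true for all $\alpha$.

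Otherwise all weights are powers of one integer $a\ge2$. Any path can be completed to a loop at $v$ by adding boundedly many steps at its two ends. So $n_k$ times a bounded integer is a power of $a$. Since the ratios are bounded, $\D$ is equivalent to $(a^k)$. In this case the conjecture for $\D$ is the same statement as the conjecture for $(a^k)$.

\subsection{The scope of Corollary \ref{random}}
If all ratios of $\D$ are powers of $a$, then \eqref{MLC} for $\D$ implies \eqref{MLC} for $(a^k)$, by Lemma \ref{reform}(a). So an extension of Corollary \ref{random} to any further distribution would prove the conjecture for a geometric progression.

Next, give $\{2,3\}^{\N}$ the usual metric, in which it has Hausdorff dimension $1$. Consider the chains whose ratios are concatenations of blocks of length $2s$, each with $s$ twos and $s$ threes. They form a set of dimension $\frac1{2s}\log_2\binom{2s}{s}$, which tends to $1$ as $s\to\infty$. All of them are equivalent to $(6^k)$. Hence, if the chains in $\{2,3\}^{\N}$ for which the conjecture fails form a set of dimension less than $1$, then the conjecture is true for $(6^k)$.

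\end{document}
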